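# The Kato square root problem for Hörmander operators with drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Kato square root problem for operators $X_0+\sum X_i^*a_{ij}X_j$ with bounded, measurable, complex elliptic coefficients. The domain of the square root consists of the functions with one derivative along $X_1,\dots,X_m$ and half a derivative along $X_0$. This holds for arbitrary Hörmander vector fields on compact manifolds, and for uniformly Hörmander fields on manifolds of bounded geometry. It also holds, with no bracket condition, for real-analytic fields on compact manifolds and for generators of any Lie group action. Finally, we prove the homogeneous subelliptic Kato estimate on all connected Lie groups of polynomial growth, which Bandara, ter Elst and McIntosh left open.

## 1. Introduction

### Known results

Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [AHLMT] proved Kato's conjecture $\|(-\operatorname{div}A\nabla)^{1/2}u\|_2\approx\|\nabla u\|_2$ on $\mathbb R^n$. Morris [Mo] extended it to submanifolds. For operators built from vector fields, the best results known to me are the following.

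*Without drift.* Bandara, ter Elst and McIntosh [BEM] treated invariant Hörmander fields on connected Lie groups. They obtained homogeneous estimates on local direct products of a compact and a nilpotent group. On general groups of polynomial growth they obtained them only for strongly elliptic operators, and they left the subelliptic case open.

*With drift.* The drift $\partial_t$ was treated by Nyström [N1], by Auscher, Egert and Nyström [AEN], and with weights by Ataei, Egert and Nyström [AtEN]. Very recently Nyström [N2] treated the kinetic operator $\partial_t+v\cdot\nabla_x-\operatorname{div}_vA\nabla_v$. These results concern two particular homogeneous groups.

### Setting

A *system* is a $\sigma$-finite measure space $\Omega$ with separable $H=L^2(\Omega)$, together with skew-adjoint operators $Z_0,\dots,Z_m$ on $H$. Put
$$Du=(Z_1u,\dots,Z_mu),\qquad V=\bigcap_{j\ge1}\operatorname{dom}Z_j,\qquad E=V\cap\operatorname{dom}|Z_0|^{1/2},$$
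$$\|u\|_E^2=\|u\|^2+\|Du\|^2+\||Z_0|^{1/2}u\|^2 .$$

Let $X$ be a complete smooth real vector field on a manifold with a smooth positive measure. Its flow induces a unitary group on $L^2$ with generator $Z=X+\frac12\operatorname{div}X$, for which $C_c^\infty$ is a core. In this way vector fields $X_0,\dots,X_m$ define a system. We consider three classes of systems.

**(a) Finite type.** $\Omega$ is a compact manifold without boundary, and the $C^\infty$-module generated by the $X_j$ and their iterated brackets is finitely generated. This holds under Hörmander's condition, that the $X_j$ and their brackets span every tangent space. It also holds for all real-analytic fields, by the Noetherian property of analytic functions on a closed cube [F] and a partition of unity.

**(b) Bounded geometry.** $\Omega$ is a Riemannian manifold of bounded geometry. The $X_j$ and all their covariant derivatives are bounded. The $X_j$ and their brackets up to some fixed length form a list $(Y_k)$ with $\sum_k|\xi(Y_k)|^2\gtrsim|\xi|^2$ on $T^*\Omega$.

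**(c) Group actions.** A Lie group $G$ acts measurably on $\Omega$ from the right. We are given a strongly continuous unitary representation $\pi$ on $H$ with $\pi(g)(au)=a(\,\cdot\,g)\,\pi(g)u$ for all bounded measurable $a$. The $X_j$ are arbitrary elements of the Lie algebra, and $Z_j$ generates $\pi(\exp tX_j)$.

Fix $0<\kappa\le1$. Let $A,b,b',b_0$ be measurable complex coefficients, bounded by $1/\kappa$, with $\operatorname{Re}(A\xi,\xi)\ge\kappa|\xi|^2$ at every point. Write $Z_0=U|Z_0|$ for the polar decomposition. Define $\mathcal L$ from $E$ to its antidual $E^*$ by
$$\langle\mathcal Lu,w\rangle=\langle U|Z_0|^{1/2}u,|Z_0|^{1/2}w\rangle+\langle ADu+b'u,Dw\rangle+\langle b\cdot Du+b_0u,w\rangle. \tag{1}$$
Let $L$ be the restriction of $\mathcal L$ to $\{u\in E:\mathcal Lu\in H\}$.

### New results

**Theorem 1.** *In each of the cases (a), (b), (c), suppose that $\operatorname{Re}\langle\mathcal Lu,u\rangle\ge0$ on $E$. Then $L$ is maximal accretive, $\operatorname{dom}\sqrt L=\operatorname{dom}\sqrt{L^*}=E$, and*
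$$\|\sqrt Lu\|+\|u\|\approx\|u\|_E .$$
*The constants depend only on $\kappa$ and the system. In case (c) they depend only on $\kappa$, $G$ and the $X_j$.*

*Moreover, $\operatorname{dom}L$ contains all weak solutions: if $u\in V$, $f\in H$, and the right side of (1), with its first term read as $-\langle u,Z_0w\rangle$, equals $\langle f,w\rangle$ for all $w\in V\cap\operatorname{dom}Z_0$, then $u\in\operatorname{dom}L$ and $Lu=f$.*

The accretivity assumption is automatic when $b,b',b_0$ vanish. In general it holds after adding a constant to $b_0$.

**Theorem 2.** *Let $b,b',b_0$ vanish. The homogeneous estimate*
$$\|\sqrt Lu\|\approx\|Du\|+\||Z_0|^{1/2}u\| \tag{2}$$

1. *holds in case (c) whenever $G$ is nilpotent;*
2. *holds on $L^2(G)$ when $G$ is connected and has polynomial growth, $X_0=0$, and the left-invariant fields $X_1,\dots,X_m$ generate the Lie algebra;*
3. *fails for some systems of type (c).*

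Part 2 answers the question raised after Theorem 1.2 of [BEM] for pointwise elliptic coefficients. That paper also allows Gårding ellipticity and a multiplicative perturbation, which we do not consider.

**Corollary 3.** *Let $m\le N$ and $\nabla'=(\partial_1,\dots,\partial_m)$ on $\mathbb R^N$. Let $A$ be as above, depending on all variables.*

1. *Let $B$ be any real $N\times N$ matrix and $Y=\partial_t+Bx\cdot\nabla+\frac12\operatorname{tr}B$. On $L^2(\mathbb R^{1+N})$, the square root of $Y-\nabla'\cdot A\nabla'$ has domain $\operatorname{dom}\nabla'\cap\operatorname{dom}|Y|^{1/2}$. The same holds on $L^2(\mathbb R^N)$ without $\partial_t$. If $B$ is nilpotent, (2) holds.*
2. *Let $B$ be skew-symmetric and $Y=Bx\cdot\nabla$. On $L^2$ of the standard Gaussian measure, the square root of $Y+(\nabla')^*A\nabla'$ has domain $\operatorname{dom}\nabla'\cap\operatorname{dom}|Y|^{1/2}$.*

The parabolic and kinetic Kato estimates correspond to $B=0$ and to one matrix with $B^2=0$.

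### Method

The organizing idea comes from the global $L^p$ estimates of Bramanti, Cupini, Lanconelli and Priola [BCLP] for degenerate Ornstein–Uhlenbeck operators. When there are no dilations, they do singular integral theory on one bounded piece only, using the intrinsic distance. They then copy the estimate by translations and sum with bounded overlap.

We apply this scheme to a quadratic resolvent estimate. The bounded piece is a torus, and the covering becomes an isometry $J$ that commutes with the operators up to lower-order terms. In case (a), flows replace the translations.

On the torus we use the $T(b)$ method of [AHLMT], organized as in [AtEN, N2]. A fourth-order self-adjoint operator supplies the smoothing, as in [N2]. Two ingredients of [N2] are unavailable for general fields: the Fourier multiplier giving hidden coercivity, and affine test functions. We replace the first by comparison with the operator $A=I$, in the spirit of [AIN]. We replace the second by test functions that need not be gradients, in the spirit of [AKM].

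## 2. A property that can be transferred

Let $E\subset H\subset E^*$ be Hilbert spaces with dense inclusions and $\|u\|\le\|u\|_E$. Put $\|u\|_\lambda^2=\|u\|^2+\lambda^2\|u\|_E^2$. The dual norm satisfies
$$\|f\|_{\lambda,*}\le\min(\|f\|,\lambda^{-1}\|f\|_{E^*}).$$

Let $C\ge1$. We say that $\mathcal L:E\to E^*$ has **property $\mathrm K(C)$** if $\|\mathcal L\|\le C$ and both $\mathcal L$ and $\mathcal L^*$ satisfy
$$\|u\|_\lambda\le C\|(1+\lambda^2\mathcal L)u\|_{\lambda,*}\qquad(u\in E,\ 0<\lambda\le1/C), \tag{I}$$
$$\int_0^{1/C}\|\lambda R_\lambda f\|^2\frac{d\lambda}\lambda\le C^2\|f\|_{E^*}^2\qquad(f\in E^*). \tag{Q}$$
Here $R_\lambda=(1+\lambda^2\mathcal L)^{-1}:E^*\to E$, which exists by (I) for $\mathcal L$ and $\mathcal L^*$. Clearly $\mathrm K(C)$ implies $\mathrm K(C')$ for $C'\ge C$.

**Lemma 4.** *Suppose that $\mathcal L$ has $\mathrm K(C)$ and $\operatorname{Re}\langle\mathcal Lu,u\rangle\ge0$. Then its part $L$ in $H$ is maximal accretive, $\operatorname{dom}\sqrt L=\operatorname{dom}\sqrt{L^*}=E$, and $\|\sqrt Lu\|+\|u\|\approx\|u\|_E$, with constants depending only on $C$.*

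*Proof.* The map $C^2+\mathcal L:E\to E^*$ is an isomorphism. Hence $L$ is maximal accretive, $\operatorname{dom}L$ is dense in $E$, and $L^*$ is the part of $\mathcal L^*$. McIntosh's quadratic estimate for maximal accretive operators [Mc] gives
$$\|\sqrt Lu\|^2\approx\int_0^\infty\|\lambda(1+\lambda^2L)^{-1}Lu\|^2\frac{d\lambda}\lambda\qquad(u\in\operatorname{dom}L). \tag{3}$$
Use (Q) for $\lambda\le1/C$, and the bound $2\|u\|/\lambda$ for larger $\lambda$. This gives $\|\sqrt Lu\|\lesssim\|u\|_E$, and by density $E\subset\operatorname{dom}\sqrt L$. The same holds for $L^*$.

For $u\in\operatorname{dom}L$ and $w\in E$ we now have
$$|\langle Lu,w\rangle|=|\langle\sqrt Lu,\sqrt{L^*}w\rangle|\lesssim\|\sqrt Lu\|\|w\|_E.$$
Thus $\|u\|_E\lesssim\|(C^2+\mathcal L)u\|_{E^*}\lesssim\|u\|+\|\sqrt Lu\|$. Since $\operatorname{dom}L$ is a core for $\sqrt L$, the claim follows. ∎

**Lemma 5.** *Let $\mathcal L:E\to E^*$ be bounded, and let $\tilde{\mathcal L}:\tilde E\to\tilde E^*$ have $\mathrm K(C)$. Let $J:H\to\tilde H$ be an isometry such that $J:E\to\tilde E$ and $J^*:\tilde E\to E$ are bounded. Extend $J$ to $E^*$ by duality. Suppose that both $\mathcal T=\tilde{\mathcal L}J-J\mathcal L$ and $\mathcal T=\tilde{\mathcal L}^*J-J\mathcal L^*$ satisfy*
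$$|\langle\mathcal Tu,W\rangle|\le C_1\big(\|u\|_E\|W\|+\|u\|\|W\|_{\tilde E}\big). \tag{4}$$
*Then $\mathcal L$ has $\mathrm K(C')$, where $C'$ depends only on upper bounds for $C$, $C_1$ and the norms of $\mathcal L,J,J^*$.*

*Proof.* By (4), $\|\lambda^2\mathcal Tu\|_{\lambda,*}\le2C_1\lambda\|u\|_\lambda$. Also
$$(1+\lambda^2\tilde{\mathcal L})Ju=J(1+\lambda^2\mathcal L)u+\lambda^2\mathcal Tu .$$
Since $J^*J=1$,
$$\|u\|_\lambda\lesssim\|Ju\|_\lambda\lesssim\|(1+\lambda^2\mathcal L)u\|_{\lambda,*}+\lambda\|u\|_\lambda .$$
This gives (I) for small $\lambda$, and likewise for $\mathcal L^*$.

Taking $u=R_\lambda f$, we get $JR_\lambda f=\tilde R_\lambda Jf+\tilde R_\lambda\lambda^2\mathcal TR_\lambda f$. The last term has norm
$$\lesssim\lambda\|R_\lambda f\|_\lambda\lesssim\lambda\|f\|_{\lambda,*}\le\|f\|_{E^*}.$$
So (Q) for $\tilde{\mathcal L}$ gives (Q) for $\mathcal L$. The adjoint is treated in the same way. ∎

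With $J=1$, Lemma 5 disposes of the lower-order terms. **In Sections 2–6 we henceforth take $b,b',b_0=0$.**

**Lemma 6.** *Consider two systems with $\tilde m\ge m$ and coefficient matrices $A,\tilde A$. Put $Z_j=0$ for $m<j\le\tilde m$, and extend $A$ by an identity block. Let $J:H\to\tilde H$ be an isometry such that*

- *$J\operatorname{dom}Z_j\subset\operatorname{dom}\tilde Z_j$, and $B_j=\tilde Z_jJ-JZ_j$ has norm at most $\beta$, for $0\le j\le\tilde m$;*
- *$\tilde AJ=JA$ and $\tilde A^*J=JA^*$.*

*If $\tilde{\mathcal L}$ has $\mathrm K(C)$, then $\mathcal L$ has $\mathrm K(\Psi(C,\beta))$. The function $\Psi$ depends only on $\kappa$ and $\tilde m$.*

*Proof.* Taking adjoints gives $J^*\operatorname{dom}\tilde Z_j\subset\operatorname{dom}Z_j$ and $Z_jJ^*=J^*\tilde Z_j+B_j^*$. By interpolation, $J$ and $J^*$ are bounded between $\operatorname{dom}|Z_0|^{1/2}$ and $\operatorname{dom}|\tilde Z_0|^{1/2}$. Hence they are bounded between $E$ and $\tilde E$, and $E=J^*\tilde E$ is dense in $H$. Finally,
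$$\langle\mathcal Tu,W\rangle=\langle B_0u,W\rangle+\langle\tilde A(B_ju)_{j\ge1},\tilde DW\rangle-\langle ADu,(B_j^*W)_{j\ge1}\rangle .$$
Here the identity for the drift terms extends from $\operatorname{dom}Z_0$ to $\operatorname{dom}|Z_0|^{1/2}$ by density. This proves (4). The adjoint has the same form. ∎

## 3. Dyadic cubes and a stopping time

Let $(M,\rho)$ be a metric space with a doubling measure $|\cdot|$. By Christ's theorem [Ch, Theorem 11] there are $\delta,\theta\in(0,1)$ and nested partitions $\mathcal Q_k$ of $M$, up to null sets, with the following properties. Each $Q\in\mathcal Q_k$ has diameter $\lesssim\ell(Q):=\delta^k$, contains a ball of radius $\approx\ell(Q)$, and satisfies
$$|\{x\in Q:\rho(x,M\setminus Q)\le t\ell(Q)\}|\lesssim t^\theta|Q|. \tag{5}$$
Write $F_Q$ for the mean of $F$ on $Q$. For $\delta^{k+1}<\lambda\le\delta^k$, put $\mathcal Q(\lambda)=\mathcal Q_k$ and $\mathbb A_\lambda F=\sum_{Q\in\mathcal Q(\lambda)}F_Q1_Q$.

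The next lemma is the stopping-time argument of [AHLMT]. The map $\phi$ is the identity except in Section 6.

**Lemma 7.** *Let $\phi:\Omega\to M$ be measurable and send almost every point into a cube of each generation. Put $\hat Q=\phi^{-1}(Q)\times(0,\ell(Q)]$. Let $\ell_0\in\{1,\infty\}$ and $C_0\ge1$, and let $\gamma_\lambda(x)$ be a measurable family of linear functionals on $\mathbb C^n$. Suppose that for each cube $Q$ with $\ell(Q)\le\ell_0$ and each unit $w\in\mathbb C^n$ there is $h:Q\to\mathbb C^n$ with*
$$|h_Q-w|\le\tfrac14,\qquad(|h|^2)_Q\le C_0,\qquad\iint_{\hat Q}|\gamma_\lambda\,(\mathbb A_\lambda h)\circ\phi|^2\frac{dx\,d\lambda}\lambda\le C_0|Q| .$$
*Then $\int_0^{\ell_0}\|\gamma_\lambda\,(\mathbb A_\lambda F)\circ\phi\|^2\,d\lambda/\lambda\lesssim\|F\|^2$ for all $F\in L^2(M;\mathbb C^n)$.*

*Proof.* Put $d\nu=|\gamma_\lambda(x)|^2dx\,d\lambda/\lambda$. By the dyadic Carleson embedding theorem, it suffices to prove $\nu(\hat Q)\lesssim|Q|$.

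Write $\gamma_\lambda(x)z=(z,g_\lambda(x))$. Let $\Gamma_w$ be the set where $g\ne0$ and $|g/|g|-w|\le1/(32C_0)$. Finitely many of these sets cover $\{g\ne0\}$, so we may fix $w$.

Let $Q_j$ be the maximal descendants of $Q$ such that $\operatorname{Re}(h_{Q_j},w)<\frac12$ or $|h|_{Q_j}>8C_0$. They are proper descendants. The union $O$ of those of the second kind satisfies
$$\Big(\int_O|h|\Big)^2\le C_0|Q||O|\le\tfrac18|Q|\int_O|h|.$$
Hence, with $Q'=Q\setminus\bigcup Q_j$,
$$\tfrac34|Q|\le\operatorname{Re}\int_Q(h,w)\le\tfrac12|Q|+\tfrac18|Q|+(C_0|Q||Q'|)^{1/2}.$$
Therefore $\sum|Q_j|\le(1-\frac1{64C_0})|Q|$.

On $\hat Q\setminus\bigcup\hat Q_j$, the vector $z=\mathbb A_\lambda h(\phi(x))$ satisfies $|(z,w)|\ge\frac12$ and $|z|\le8C_0$. On $\Gamma_w$ this gives $|\gamma_\lambda z|\ge|\gamma_\lambda|/4$. Thus
$$\nu\Big(\Gamma_w\cap\hat Q\setminus\bigcup\hat Q_j\Big)\le16C_0|Q|.$$
Repeat the construction in each $Q_j$ and sum the geometric series. ∎

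## 4. The local theorem

**Proposition 8.** *Let $X_0,\dots,X_m$ satisfy Hörmander's condition on $M=\mathbb T^q$ with Lebesgue measure. Then $\mathcal L$ has $\mathrm K(C)$, with $C$ depending only on the fields and $\kappa$.*

Since $\mathcal L^*$ corresponds to $(-X_0,A^*)$, it suffices to prove (I) and (Q) for $\mathcal L$. In this section $0<\lambda\le1$.

### 4.1 Two classical results

Give $X_0$ weight 2 and the other fields weight 1. Put $\|u\|_{(k)}=\sum\|X_Iu\|$, summed over all words $X_I$ of weight $|I|\le k$.

**Subelliptic estimates** ([H], [RS, §18]; see also [BB]). The operator $\mathcal H=\sum_{j\ge1}X_j^2+X_0$ is hypoelliptic, also after adding a smooth function. For even $k\ge0$ and smooth $u$,
$$\|u\|_{(k+2)}\le C_k(\|\mathcal Hu\|_{(k)}+\|u\|). \tag{6}$$

**Geometry** ([NSW]; see also [SS, §7.1]). Let $Y_i$, of weights $d_i$, list the $X_j$ and their brackets up to a weight at which they span. Let $\rho(x,y)$ be the infimum of those $r$ for which $x$ and $y$ are joined in unit time by a path of velocity $\sum a_i(t)Y_i$ with $|a_i|<r^{d_i}$.

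Then $\rho$ is a metric inducing the usual topology, and Lebesgue measure is doubling. There are $r_0,K$ such that, for each $x$ and each $r\le r_0$, some diffeomorphism $\Phi$ of the Euclidean unit ball $\mathbb B$ onto an open set satisfies
$$B(x,r)\subset\Phi(\tfrac12\mathbb B),\qquad\Phi(\mathbb B)\subset B(x,Kr),\qquad|\det d\Phi|\approx|B(x,r)| .$$
The fields $\Phi^*(r^{d_i}Y_i)$ are bounded and span, uniformly in $x$ and $r$.

We need three consequences. First, the Euclidean Poincaré inequality in these charts gives
$$\inf_{c}\int_{B(x,r)}|F-c|^2\lesssim\sum_ir^{2d_i}\int_{B(x,Kr)}|Y_iF|^2 . \tag{7}$$
After enlarging $K$, this also holds for $r>r_0$, by the Poincaré inequality on $M$.

Second, for $S\subset M$ and $0<r\le1+\operatorname{diam}M$ there is a smooth $\eta:M\to[0,1]$ with
$$\eta=1\text{ on }S,\quad\eta=0\text{ where }\rho(\cdot,S)\ge r,\quad|X_j\eta|\lesssim r^{-1}\ (j\ge1),\quad|X_0\eta|\lesssim r^{-2}. \tag{8}$$
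To construct it, take a maximal $cr$-separated subset of $S$, with $c$ a small constant. At each of its points transplant a standard bump by $\Phi$, obtaining functions $\eta_k$. Their supports have bounded overlap, and $\eta=1-\prod(1-\eta_k)$ works.

Third, for $f\in V$, $\ell(Q)\le1$ and $0<t\le1$,
$$|(Df)_Q|\lesssim(t\ell(Q))^{-1}(|f|^2)_Q^{1/2}+t^{\theta/2}(|Df|^2)_Q^{1/2}. \tag{9}$$
Indeed, use (8) with $S=M\setminus Q$ and $r=t\ell(Q)$. Integrate $(1-\eta)Df$ by parts, and estimate $\int_Q\eta\,Df$ by (5).

### 4.2 The energy space

Put $T_\pm=1\pm Z_0-\sum_{j\ge1}Z_j^2$.

**Lemma 9.** *There is a self-adjoint operator $\Lambda\ge1$ with the following properties.*

1. *$E=\operatorname{dom}\Lambda$ with equivalent norms, and $C^\infty$ is dense in $E$. For smooth $u$, $\|T_\pm u\|\approx\|\Lambda^2u\|$.*
2. *If $u\in H$ and the distribution $T_+u$ lies in $E^*$, then $u\in E$ and $\|u\|_E\lesssim\|T_+u\|_{E^*}$.*
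3. *If $u$ has $\Lambda$-spectrum in $[1,s]$, then $u$ is smooth and $\|u\|_{(k)}\le C_ks^k\|u\|$ for all $k$.*

*Proof.* The operators $T_\pm$ are formal adjoints, and $\|u\|\le\|T_\pm u\|$ on $C^\infty$. By duality and hypoellipticity they are bijections of $C^\infty$.

Up to a smooth function, $-T_\pm$ is the operator $\mathcal H$ with drift $\mp X_0+\sum_{j\ge1}(\operatorname{div}X_j)X_j$. This drift defines equivalent norms $\|\cdot\|_{(k)}$. So (6) and induction give $\|u\|_{(k+2)}\lesssim\|T_\pm u\|_{(k)}$ for even $k$.

The operator $P=T_-T_+\ge1$ is a bijection of $C^\infty$. Hence it is essentially self-adjoint, and $C^\infty$ is a core for every positive power of $\Lambda=\bar P^{1/4}$. For smooth $u$,
$$\|\Lambda^2u\|=\|T_+u\|\approx\|u\|_{(2)}\approx\|T_-u\|,\qquad\|u\|_{(4k)}\lesssim\|\Lambda^{4k}u\| .$$

If $u$ has spectrum in $[1,s]$, then all $X_Iu$ lie in $L^2$, so $u$ is smooth. For a word $Z_I$ in the $Z_j$, two applications of Cauchy–Schwarz give
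$$\|Z_Iu\|^4\le\|(Z_I^*Z_I)^2u\|\,\|u\|^3\lesssim s^{4|I|}\|u\|^4.$$
This proves part 3.

Let $\mathsf H^s$ be the Hilbert scale of $\Lambda$. We have $\|Z_0u\|+\sum_{j\ge1}\|Z_j^2u\|\lesssim\|\Lambda^2u\|$, so the Heinz inequality gives $\mathsf H^1\subset E$ continuously.

Both $T_\pm:\mathsf H^2\to\mathsf H^0$ are isomorphisms. By duality and interpolation, so are $T_+:\mathsf H^0\to\mathsf H^{-2}$ and $T_+:\mathsf H^1\to\mathsf H^{-1}$. Consequently $u\in H$ and $T_+u\in\mathsf H^{-1}$ imply $u\in\mathsf H^1$.

If $u\in E$ and $w$ is smooth, then $|\langle u,T_-w\rangle|\le\|u\|_E\|w\|_E\lesssim\|u\|_E\|\Lambda w\|$. Thus $T_+u\in\mathsf H^{-1}$, and $E\subset\mathsf H^1$. Parts 1 and 2 follow. ∎

**Proof of (I).** Let $u,w\in E$. Put $w_1=1_{[1,1/\lambda]}(\Lambda)w$ and $w_2=w-w_1$. Then $\|T_-w_1\|\lesssim\lambda^{-1}\|w\|_E$ and $\|w_2\|_\lambda\lesssim\lambda\|w\|_E$. Testing $T_+u$ against $w_1+w_2$ and using Lemma 9(2), we obtain
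$$\lambda\|u\|_E\lesssim\|u\|+\|\lambda^2T_+u\|_{\lambda,*}.$$
Let $f=(1+\lambda^2\mathcal L)u$. Since $\lambda^2T_+u=f-(1-\lambda^2)u+\lambda^2D^*(I-A)Du$,
$$\|u\|_\lambda\lesssim\|f\|_{\lambda,*}+\|u\|+\lambda\|Du\| .$$
On the other hand, $\|u\|^2+\kappa\lambda^2\|Du\|^2\le\operatorname{Re}\langle f,u\rangle\le\|f\|_{\lambda,*}\|u\|_\lambda$. Together these give (I) for all $\lambda\le1$. ∎

### 4.3 The principal part

Put $\Theta_\lambda F=\lambda R_\lambda D^*(AF)$. By (I) these operators are uniformly bounded on $L^2$. We claim that, if $F$ vanishes outside $S'$ and $\rho(S,S')=r$, then
$$\|\Theta_\lambda F\|_{L^2(S)}\lesssim e^{-\alpha r/\lambda}\|F\| \tag{10}$$
for a fixed $\alpha>0$.

We may assume $r\ge\lambda$. Let $u=\Theta_\lambda F$ and $\psi=e^{\alpha r\eta/\lambda}$, with $\eta$ from (8). Then $\lambda|X_j\psi|+\lambda^2|X_0\psi|\lesssim\alpha\psi$ for $j\ge1$. Smooth multipliers preserve $E$, by interpolation. By density of $C^\infty$,
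$$\operatorname{Re}\langle Z_0u,\psi^2u\rangle=-\int\psi(X_0\psi)|u|^2.$$
Test the equation $u+\lambda^2\mathcal Lu=\lambda D^*(AF)$ with $\psi^2u$. With $e=\|\psi u\|+\lambda\|\psi Du\|$, this gives $e^2\lesssim\alpha e^2+\|\psi F\|e$. For small $\alpha$ we get $e\lesssim\|\psi F\|=\|F\|$, which proves (10).

Define $\gamma_\lambda(x)w=(\Theta_\lambda w)(x)$ for constant $w\in\mathbb C^m$. For $Q\in\mathcal Q(\lambda)$, let $B_Q\supset Q$ be a ball of radius $\approx\lambda$. Splitting into annuli and using (10), we have for every $n$
$$\int_Q|\Theta_\lambda F|^2\le C_n\sum_{j\ge0}2^{-jn}\int_{2^jB_Q}|F|^2. \tag{11}$$
By doubling, $\int_Q|\gamma_\lambda|^2\lesssim|Q|$. Hence
$$\|\gamma_\lambda\mathbb A_\lambda F\|\lesssim\|\mathbb A_\lambda F\|. \tag{12}$$

On $Q$ we have $(\Theta_\lambda-\gamma_\lambda\mathbb A_\lambda)F=\Theta_\lambda(F-F_Q)$. For smooth $F$, doubling and (7) give
$$\int_{2^jB_Q}|F-F_Q|^2\lesssim2^{Cj}\sum_i\lambda^{2d_i}\int_{K2^jB_Q}|Y_iF|^2 .$$
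The balls $K2^jB_Q$ have overlap $\lesssim2^{Cj}$. Summing (11) over $Q$, with $n$ large, yields
$$\|(\Theta_\lambda-\gamma_\lambda\mathbb A_\lambda)F\|\lesssim\sum_i\lambda^{d_i}\|Y_iF\|. \tag{13}$$

**Lemma 10.** *For $u\in E$, the error $\mathcal E_\lambda u=\lambda R_\lambda\mathcal Lu-\gamma_\lambda\mathbb A_\lambda Du$ satisfies*
$$\int_0^1\|\mathcal E_\lambda u\|^2\frac{d\lambda}\lambda\lesssim\|u\|_E^2.$$

*Proof.* Each $\mathcal E_\lambda:E\to H$ is bounded. Suppose first that $u$ has $\Lambda$-spectrum in $[s,2s)$, with $s\ge1$. We show that
$$\|\mathcal E_\lambda u\|\lesssim\min\{\lambda s,(\lambda s)^{-\theta/4}\}\,s\|u\|. \tag{14}$$

If $\lambda s\le1$, write $\mathcal E_\lambda u=\lambda R_\lambda Z_0u+(\Theta_\lambda-\gamma_\lambda\mathbb A_\lambda)Du$. By (13) and Lemma 9(3), its norm is
$$\lesssim\Big(\lambda s^2+\sum_i\lambda^{d_i}s^{d_i+1}\Big)\|u\|\lesssim\lambda s^2\|u\|.$$

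If $\lambda s>1$, then $\lambda R_\lambda\mathcal Lu=\lambda^{-1}(u-R_\lambda u)$ has norm at most $2\lambda^{-1}\|u\|$. By (12) and (9), with $t=(\lambda s)^{-1/2}$,
$$\|\gamma_\lambda\mathbb A_\lambda Du\|\lesssim\big((\lambda s)^{-1/2}+(\lambda s)^{-\theta/4}\big)s\|u\| .$$
This proves (14).

For general $u$, put $u_k=1_{[2^k,2^{k+1})}(\Lambda)u$. By (14) and Schur's test, the integral is $\lesssim\sum_k4^k\|u_k\|^2\approx\|u\|_E^2$. ∎

### 4.4 Test functions and the proof of (Q)

Fix a cube $Q$ with $\ell=\ell(Q)\le1$ and a unit vector $w\in\mathbb C^m$. Let $B$ be a ball of radius $\approx\ell$ containing the $\ell$-neighbourhood of $Q$. For $0<\varepsilon<1$ put
$$\tau=\varepsilon\ell,\qquad f=\tau\Theta_\tau(1_Bw),\qquad h=w-Df .$$
By (I), with constants independent of $\varepsilon$,
$$\|f\|\lesssim\tau|Q|^{1/2},\qquad\|f\|_E\lesssim|Q|^{1/2}.$$
Thus $(|h|^2)_Q\lesssim1$. By (9) with $t=\varepsilon^{1/2}$, we have $|h_Q-w|\lesssim\varepsilon^{1/2}+\varepsilon^{\theta/4}$. Fix $\varepsilon$ so that $|h_Q-w|\le\frac14$.

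Since $\mathcal Lf=D^*(A1_Bw)-\tau^{-2}f$,
$$\gamma_\lambda\mathbb A_\lambda h=\Theta_\lambda(1_{M\setminus B}w)+\lambda\tau^{-2}R_\lambda f+\mathcal E_\lambda f. \tag{15}$$
Let $\lambda\le\ell$. By (10) and doubling, the first term has $L^2(Q)$-norm $\lesssim(\lambda/\ell)|Q|^{1/2}$. The second has norm $\lesssim(\lambda/\tau)|Q|^{1/2}$. Lemma 10 controls the third. Therefore
$$\iint_{\hat Q}|\gamma_\lambda\mathbb A_\lambda h|^2\frac{dx\,d\lambda}\lambda\lesssim|Q|.$$

Lemmas 7 and 10 now give $\int_0^1\|\lambda R_\lambda\mathcal Lu\|^2d\lambda/\lambda\lesssim\|u\|_E^2$. By (I) at $\lambda=1$, each $g\in E^*$ equals $u+\mathcal Lu$ with $\|u\|_E\lesssim\|g\|_{E^*}$. This gives (Q) and proves Proposition 8. ∎

## 5. Proof of Theorem 1

### 5.1 Uniformity

We did not track constants in Section 4. The next lemma recovers uniformity, using the device behind the special curve lemma of [KM].

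**Lemma 11.** *Let $\mathcal F$ be a $C^\infty$-compact set of Hörmander tuples $(X_0,\dots,X_m)$ on $\mathbb T^q$. For fixed $\kappa$, one constant in Proposition 8 serves all of $\mathcal F$.*

*Proof.* Fix smooth functions $\beta_n:\mathbb T\to[0,1]$ with disjoint supports. Fix also smooth $\chi_n$ with $\|\chi_n\|_2=1$ and $\beta_n=1$ on $\operatorname{supp}\chi_n$.

Suppose that the lemma fails. Then there are tuples $X^{(n)}\to X^{(\infty)}$ in $\mathcal F$ and matrices $A_n$ for which $\mathrm K(C_n)$ fails, with $C_n\to\infty$. Passing to a subsequence and relabelling, we may assume that $C_n\ge\Psi(n,\|\chi_n'\|_2)$. We may also assume that
$$X(s)=X^{(\infty)}+\sum_n\beta_n(s)\,(X^{(n)}-X^{(\infty)})$$
converges in $C^\infty(\mathbb T^{q+1})$, and that every $X(s)$ satisfies Hörmander's condition, since that condition is open.

Adjoin $X_{m+1}=\partial_s$. This gives a Hörmander tuple on $\mathbb T^{q+1}$. By Proposition 8 it has $\mathrm K(C_*)$ for all admissible coefficients, with one constant $C_*$. Apply Lemma 6 with $Ju=\chi_n(s)u$ and $\tilde A=A_n\oplus1$. For $n\ge C_*$ it shows that $(X^{(n)},A_n)$ has $\mathrm K(C_n)$, a contradiction. ∎

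Let $\Sigma$ be a $\sigma$-finite measure space with separable $L^2$, and let $s\mapsto X^s\in\mathcal F$ be measurable. The fields $X^s$ act fibrewise on $L^2(\Sigma\times\mathbb T^q)$. We call this a *fibred system*.

Its energy space $\tilde E$ is the direct integral of the fibre spaces $E_s$. By Lemma 9, a countable dense subset of $C^\infty(\mathbb T^q)$ is dense in every $E_s$ and provides the measurable structure. The operator $\tilde{\mathcal L}$ is decomposable, and the squared inequalities (I) and (Q) integrate over $s$. Hence **every fibred system has $\mathrm K(C)$, with $C$ depending only on $\mathcal F$ and $\kappa$.**

### 5.2 The covering isometries

In each case we construct Hörmander fields $\tilde X_j^s$ on a small ball $\mathbb B\subset\mathbb R^q$, coefficients $\tilde A$, and an isometry $J:H\to L^2(\Sigma\times\frac12\mathbb B)$.

To pass to the torus, regard $\mathbb B$ as a subset of $\mathbb T^q$. Choose $\zeta\in C_c^\infty(\mathbb B)$ equal to 1 near the closure of $\frac12\mathbb B$. Replace $\tilde X_j^s$ by $\zeta\tilde X_j^s$, and adjoin the fields $(1-\zeta)\partial_{t_i}$. The resulting tuple satisfies Hörmander's condition on $\mathbb T^q$, and the adjoined fields annihilate the range of $J$. We extend $\tilde A$ by the identity, both in the additional indices and outside $\mathbb B$.

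Fix $\chi\in C_c^\infty(\frac12\mathbb B)$ with $\|\chi\|_2=1$. It suffices to compute each $B_j$ on a core of $Z_j$.

**Case (c).** Replace $G$ by the connected Lie subgroup whose Lie algebra is generated by the $X_j$. Let $t\mapsto g(t)$ be a chart near the identity. Let $\tilde X_j$ be the left-invariant fields $X_j$ in this chart. They satisfy Hörmander's condition. Put $\Sigma=\Omega$ and
$$Ju(\cdot,t)=\chi(t)\,\pi(g(t))u,\qquad\tilde A(x,t)=A(x\,g(t)).$$
On smooth vectors $\tilde X_j(\pi(g)u)=\pi(g)Z_ju$. Hence $B_ju=(\tilde Z_j\chi)\,\pi(g(t))u$. The family $\mathcal F$ is a single tuple, and no bound depends on $\Omega$ or $\pi$.

**Case (b).** Bounded geometry provides countably many normal charts $\Phi_s:\mathbb B\to\Omega$ with bounded overlap. It also provides smooth real $\chi_s$, supported in $\Phi_s(\frac12\mathbb B)$, with $\sum\chi_s^2=1$ and uniformly bounded gradients [Sh]. Put
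$$Ju(s,\cdot)=(\operatorname{Jac}\Phi_s)^{1/2}(\chi_su)\circ\Phi_s,\qquad\tilde X_j^s=\Phi_s^*X_j,\qquad\tilde A(s,\cdot)=A\circ\Phi_s .$$
Then $B_j$ is given by the formula for $J$ with $X_j\chi_s$ in place of $\chi_s$, so it is bounded. The tuples $\tilde X^s$ are bounded in $C^\infty$ and uniformly Hörmander. By Arzelà–Ascoli, their extensions lie in a compact set of Hörmander tuples.

**Case (a).** Choose iterated brackets $Y_1,\dots,Y_q$, including $X_0,\dots,X_m$, that generate the module. Then $[Y_l,Y_k]=\sum_nc_{lk}^nY_n$ with smooth $c_{lk}^n$. Put
$$Y_t=\sum_lt_lY_l,\qquad\Gamma(x,t)=e^{Y_t}x.$$
We first lift the $Y_k$ through $\Gamma$, as is done for singular foliations in [AS].

In local coordinates, $\xi(\sigma)=\partial_{t_i}e^{\sigma Y_t}x$ solves $\xi'=(dY_t)\xi+Y_i$ with $\xi(0)=0$. Substitution shows that $\xi(\sigma)=\sum_na_n(\sigma)Y_n(e^{\sigma Y_t}x)$, where
$$a_n'+\sum_{k,l}t_l\,c_{lk}^n(e^{\sigma Y_t}x)\,a_k=\delta_{in},\qquad a_n(0)=0 .$$
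Thus $\partial_{t_i}\Gamma=\sum_na_{in}(x,t)Y_n(\Gamma)$, with a smooth matrix satisfying $a(x,0)=I$. Invert this matrix on a small ball $\mathbb B$. We obtain a frame $\tilde Y_1^x,\dots,\tilde Y_q^x$ on $\mathbb B$, smooth in $x$, with
$$\tilde Y_k^x\big(u\circ\Gamma(x,\cdot)\big)=(Y_ku)\circ\Gamma(x,\cdot). \tag{16}$$

Let $\tilde X_0^x,\dots,\tilde X_m^x$ be the members of the frame that correspond to $X_0,\dots,X_m$. Let $\hat Y_k^x$ be the bracket formed from them in the same way as $Y_k$ is formed from the $X_j$. It also satisfies (16). Therefore
$$\tilde X_{m+k}^x=\tilde Y_k^x-\hat Y_k^x\qquad(1\le k\le q)$$
annihilates every function $u\circ\Gamma(x,\cdot)$. The tuple $(\tilde X_0^x,\dots,\tilde X_{m+q}^x)$ satisfies Hörmander's condition, because its Lie algebra contains the frame. These tuples form a compact family, since $\Omega$ is compact.

Put $\Sigma=\Omega$ and
$$Ju(x,t)=\chi(t)\,(\operatorname{Jac}_x\Gamma(x,t))^{1/2}\,u(\Gamma(x,t)),\qquad\tilde A=A\circ\Gamma .$$
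Each $\Gamma(\cdot,t)$ is a diffeomorphism, so $J$ is an isometry. By (16), each $B_j$ is given by the formula for $J$ with a bounded function of $(x,t)$ in place of $\chi$.

In all three cases Lemma 6 shows that $\mathcal L$ has property K. Lemma 5 restores the lower-order terms, and Lemma 4 gives the first part of Theorem 1.

### 5.3 Weak solutions

Let $u$ be a weak solution. Then $|\langle u,Z_0w\rangle|\le C(\|w\|+\|Dw\|)$ on $V\cap\operatorname{dom}Z_0$. Taking $w=J^*W$ gives the same kind of bound for $Ju$ in the fibred system. By the Riesz representation theorem, $\tilde Z_0Ju=F_0+\tilde D^*F$ weakly, with $F_0,F\in L^2$.

Test against products $1_S(s)\varphi(t)$, with $S$ of finite measure and $\varphi$ in a countable dense subset of $C^\infty$. This shows that the equation holds in distributions on almost every fibre. By Lemma 9(2), $Ju(s)\in E_s$. By the uniform estimate (I) with $A=I$,
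$$\|Ju(s)\|_{E_s}\lesssim\|Ju(s)\|+\|\tilde DJu(s)\|+\|F_0(s)\|+\|F(s)\| .$$
Hence $Ju\in\tilde E$, and $u=J^*Ju\in E$.

The same products span a dense subspace of $\tilde E$. Applying $J^*$ shows that $V\cap\operatorname{dom}Z_0$ is dense in $E$. Therefore $\mathcal Lu=f$. ∎

## 6. Proof of Theorem 2

### Part 1

Let $\mathbb G$ be the simply connected free nilpotent group on $m+1$ generators, of the same step as $G$. For $r>0$, map its generators to $r^2X_0,rX_1,\dots,rX_m$. Compose the action and $\pi$ with the resulting homomorphism $\mathbb G\to G$. The operator of the new system is $r^2L$. Theorem 1 for $\mathbb G$ gives
$$r\|\sqrt Lu\|+\|u\|\approx\|u\|+r\|Du\|+r\||Z_0|^{1/2}u\|,$$
uniformly in $r$. Divide by $r$ and let $r\to\infty$.

### Part 2

If $G$ is compact, apply Theorem 1 to $u$ minus its mean and use the Poincaré inequality. So let $G$ be noncompact, with its Carnot–Carathéodory metric. We use the following known facts.

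- There is a quasi-isometry $\phi$ from $G$ to a simply connected nilpotent Lie group $N$ with a left-invariant Riemannian metric [Br].
- Both groups are doubling and satisfy the $L^2$ Poincaré inequality on balls [SC, §5.6].
- For a left-invariant orthonormal frame $\nabla$ on $N$ and $\Delta=\nabla^*\nabla$, one has $\|\nabla^2g\|\lesssim\|\Delta g\|$ [ERS, Proposition 4.1].

The last estimate can fail on $G$ itself, which is the obstacle noted in [BEM]. We therefore take the principal part on $N$.

The drift vanishes, so the form is coercive and $\lambda R_\lambda\mathcal Lu=\Theta_\lambda Du$. For all $\lambda>0$ we have $\|\Theta_\lambda F\|+\lambda\|D\Theta_\lambda F\|\lesssim\|F\|$. Estimate (10) also holds for all $\lambda$, by the same proof with Lipschitz cutoffs. Property (Q), applied to $D^*ADu$, gives $\int_0^1\|\Theta_\lambda Du\|^2d\lambda/\lambda\lesssim\|Du\|^2$. It remains to prove
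$$\int_1^\infty\|\Theta_\lambda Du\|^2\frac{d\lambda}\lambda\lesssim\|Du\|^2. \tag{17}$$
Indeed, (3) then gives $\|\sqrt Lu\|\lesssim\|Du\|$, and likewise for $L^*$. The reverse bound follows from $\kappa\|Du\|^2\le\operatorname{Re}\langle\sqrt Lu,\sqrt{L^*}u\rangle$.

*Step 1: coverings at unit scale* (compare [CS]). We use dyadic cubes on $N$. After moving $\phi$ a bounded distance, we may assume that it is measurable, has countable range, and takes values in a cube of each generation.

Let $(x_k)$ be a maximal 1-separated set in $G$, and put $y_k=\phi(x_k)$. For large fixed $C$, the balls $B(x_k,C)$ cover $G$ and the balls $B(y_k,C)$ cover $N$, both with bounded overlap. In particular, balls of the same radius $r\ge1$ in $G$ and $N$ have comparable measure. Take subordinate partitions of unity $\psi_k$ and $\psi_k'$ with uniformly bounded gradients. Define
$$\mathsf Su=\sum_ku_{B(x_k,1)}\,\psi_k',\qquad\mathsf Tg=\sum_kg_k\,\psi_k,\qquad g_k=g_{B(y_k,1)} .$$
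These operators preserve constants and are bounded on $L^2$. The Poincaré inequality controls differences of neighbouring means, so
$$\|\nabla\mathsf Su\|+\|u-\mathsf{TS}u\|\lesssim\|Du\|,\qquad\|D\mathsf Tg\|\lesssim\|\nabla g\|. \tag{18}$$

We claim that there is a bounded matrix function $\mathsf c$ on $G$ such that
$$\|D\mathsf Tg-\mathsf c\,\mathsf T\nabla g\|\lesssim\|\nabla^2g\|. \tag{19}$$
Given $x$, let $l$ be the first index with $x\in B(x_l,C)$. Then $D\mathsf Tg(x)=\sum_k(g_k-g_l)D\psi_k(x)$. For each $k$ occurring here and $z\in B(e,1)\subset N$, join $y_lz$ to $y_kz$ by the path
$$p_\sigma(z)=\exp\big(\sigma\log(y_ky_l^{-1})\big)\,y_lz,\qquad0\le\sigma\le1.$$
In the left-invariant frame its velocity is $\xi_{kl}(z)=\log(z^{-1}y_l^{-1}y_kz)$, which is uniformly bounded. Hence $g_k-g_l$ is the mean, over $z$ and $\sigma$, of $\xi_{kl}(z)\cdot\nabla g(p_\sigma(z))$.

Each $p_\sigma$ is a left translation and so preserves measure. By the Poincaré inequality, replacing $\nabla g(p_\sigma(z))$ by $\mathsf T\nabla g(x)$ changes this mean by $O(\|\nabla^2g\|_{L^2(B(y_l,C'))})$. Squaring and summing gives (19), with
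$$\mathsf c(x)w=\sum_k\big((\xi_{kl})_{B(e,1)}\cdot w\big)D\psi_k(x).$$

*Step 2: the principal part.* For $w\in\mathbb C^{\dim N}$ and $\lambda>1$, put $\gamma_\lambda w=\Theta_\lambda(\mathsf cw)$. This is defined in $L^2_{\rm loc}$ by (10). Put $\gamma_\lambda=0$ for $\lambda\le1$, and write $\Pi_\lambda F=\gamma_\lambda\,(\mathbb A_\lambda F)\circ\phi$.

Let $\lambda>1$ and $Q\in\mathcal Q(\lambda)$. The value $\mathsf TF(x)$ depends only on $F$ within a bounded distance of $\phi(x)$. So (10) gives
$$\int_{\phi^{-1}Q}|\Theta_\lambda(\mathsf c\,\mathsf TF)|^2\le C_n\sum_{j\ge0}2^{-jn}\int_{2^jB_Q}|F|^2 .$$
This is the analogue of (11). Apply it to constants and to $F-F_Q$, and use the Poincaré inequality on $N$ as in the proof of (13). We obtain
$$\|\Pi_\lambda F\|\lesssim\|\mathbb A_\lambda F\|,\qquad\|\Theta_\lambda(\mathsf c\,\mathsf TF)-\Pi_\lambda F\|\lesssim\lambda\|\nabla F\|. \tag{20}$$

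If $g$ has $\sqrt\Delta$-spectrum in $[s,2s)$, with $s>0$, then
$$\|\Theta_\lambda D\mathsf Tg-\Pi_\lambda\nabla g\|\lesssim\min\{\lambda s,(\lambda s)^{-\theta/4}\}\,s\|g\| .$$
For $\lambda s\le1$, this follows from (19), (20) and $\|\nabla^2g\|\lesssim s^2\|g\|$. For $\lambda s>1$, use $\|\Theta_\lambda D\mathsf Tg\|\le2\lambda^{-1}\|\mathsf Tg\|$ and (9) with $t=(\lambda s)^{-1/2}$. On $N$, (9) holds for $\nabla$ at all scales, with Lipschitz cutoffs.

Apply Schur's test to the dyadic spectral pieces of $g=\mathsf Su$. By (18) we also have $\|\Theta_\lambda D(u-\mathsf{TS}u)\|\lesssim\lambda^{-1}\|Du\|$. Hence $\mathcal E_\lambda u=\Theta_\lambda Du-\Pi_\lambda\nabla\mathsf Su$ satisfies
$$\int_1^\infty\|\mathcal E_\lambda u\|^2\frac{d\lambda}\lambda\lesssim\|Du\|^2. \tag{21}$$

*Step 3: test functions.* We verify the hypothesis of Lemma 7 with $\ell_0=\infty$. For $\ell(Q)\le1$, take $h=w$. For $\ell=\ell(Q)>1$, let $B\subset G$ be a ball of radius $\approx\ell$ containing the $\ell$-neighbourhood of $\phi^{-1}Q$. Put
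$$\tau=\varepsilon\ell,\qquad f=\tau\Theta_\tau(1_B\mathsf cw),\qquad h=w-\nabla\mathsf Sf .$$
Then $\|f\|+\|\mathsf Sf\|\lesssim\tau|Q|^{1/2}$ and $\|Df\|+\|\nabla\mathsf Sf\|\lesssim|Q|^{1/2}$. So $(|h|^2)_Q\lesssim1$, and (9) gives $|h_Q-w|\le\frac14$ for a small fixed $\varepsilon$. For $1<\lambda\le\ell$,
$$\Pi_\lambda h=\Theta_\lambda(1_{G\setminus B}\mathsf cw)+\lambda\tau^{-2}R_\lambda f+\mathcal E_\lambda f .$$
As in (15), the first two terms have $L^2(\phi^{-1}Q)$-norm $\lesssim(\lambda/\ell)|Q|^{1/2}$. The third is controlled by (21).

Lemma 7 and (18) now give $\int_1^\infty\|\Pi_\lambda\nabla\mathsf Su\|^2d\lambda/\lambda\lesssim\|Du\|^2$. Together with (21), this proves (17).

### Part 3

On $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ take $X_0=\partial_t$, $X_1=e^t\partial_x$ and $A=1$. These fields generate a measure-preserving action of the $ax+b$ group, and $L=\partial_t-e^{2t}\partial_x^2$.

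Let $\varphi(t)=\exp(-e^{2t}/2)$, so that $e^{ix}\varphi(t)$ solves the homogeneous equation. Choose $g\in C_c^\infty(\mathbb R)$ with $g(0)=1$, and put $u_n=e^{ix}\varphi(t)g(t/n)$. Then $\|u_n\|\lesssim n^{1/2}$ and $\|Lu_n\|\lesssim n^{-1/2}$. By the moment inequality,
$$\|\sqrt Lu_n\|^2\lesssim\|Lu_n\|\|u_n\|\lesssim1.$$
By Fatou's lemma, however,
$$\liminf_n\||\partial_t|^{1/2}u_n\|^2\gtrsim\iint\frac{|\varphi(t)-\varphi(t')|^2}{|t-t'|^2}\,dt\,dt'=\infty,$$
because $\varphi$ has different limits at $\pm\infty$. So (2) fails. ∎

## 7. Proof of Corollary 3

Consider the unitary operators
$$u\mapsto|\det F|^{1/2}e^{i(\xi\cdot x+\vartheta)}u(Fx+y),\qquad F\text{ invertible}.$$
They form a Lie group acting as in (c). Its generators include $X+\frac12\operatorname{div}X$ for every affine vector field $X$, and multiplication by $ix_j$.

Part 1 follows from Theorem 1, with $t$ regarded as one more coordinate. If $B$ is nilpotent, the fields generate a nilpotent Lie algebra, and Theorem 2(1) applies.

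For part 2, conjugate by the square root of the Gaussian density. This leaves $Y$ unchanged and turns $\partial_j$ into $\partial_j+x_j/2$ on $L^2(dx)$. Put $Z_0=Y$, $Z_j=\partial_j$ and $Z_{m+j}=ix_j/2$ for $1\le j\le m$. Define $P:\mathbb C^{2m}\to\mathbb C^m$ by $P(\xi,\eta)=\xi-i\eta$. Then $\nabla'$ becomes $PD$. Integration by parts on $C_c^\infty$ gives
$$\langle PDu,PDw\rangle=\langle Du,Dw\rangle-\tfrac m2\langle u,w\rangle .$$
Since $C_c^\infty$ is a core for both operators, $\operatorname{dom}\nabla'$ corresponds to $V$. Moreover,
$$\langle APDu,PDw\rangle=\langle A'Du,Dw\rangle-\tfrac{\kappa m}2\langle u,w\rangle,\qquad A'=P^*(A-\kappa I)P+\kappa I .$$
The matrix $A'$ is bounded and satisfies $\operatorname{Re}A'\ge\kappa$, and the whole form is accretive. Theorem 1 applies. ∎
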